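\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\Hm}{\mathcal{H}^m}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dv}{\operatorname{div}}

\title{The Relative Isoperimetric Inequality\\ Outside Spherical Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5cm}

\begin{quote}
\footnotesize {\bf Abstract.} The sharp relative isoperimetric inequality in the complement of a convex body in the unit sphere is established, in every dimension and for every volume. It shows that, among convex bodies of given volume, lunes have the smallest exterior isoperimetric profile. All equality cases are determined, with no smoothness assumption on the body. A sharp Faber--Krahn inequality and a dimension-free lower bound for the Neumann exponent outside a convex cone follow.
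\end{quote}

\section{Introduction}

A relative isoperimetric problem asks for the least area needed to enclose a given volume when the walls of the container are free of charge. For convex containers, lower curvature bounds provide a well developed comparison theory. For example, Bayle and Rosales \cite{BR} extended the L\'evy--Gromov inequality \cite{Gromov} to convex bodies in manifolds of positive Ricci curvature. The complement of a convex set is of a different nature, since shortest paths in it bend around the obstacle and the curvature of the wall has the wrong sign for these arguments.

After partial results by Kim \cite{Kim} and Choe \cite{Choe03}, the exterior problem in Euclidean space was solved by Choe, Ghomi, and Ritor\'e \cite{CGR06,CGR07}. They proved that a set outside a convex body has at least the relative perimeter of a half-ball of the same volume resting on a hyperplane. Fusco and Morini \cite{FM} settled the equality case for obstacles which are not smooth. The inequality has been extended to higher codimension \cite{Krummel,LWW} and to capillary energies \cite{FJMP}. Versions in Cartan--Hadamard manifolds of dimension three and four are due to Choe and Ritor\'e \cite{CR} and to Choe \cite{Choe06}, respectively.

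Much less is known in positive curvature. Seo \cite{Seo} proved the sharp inequality on simply connected surfaces with a nonpositive upper curvature bound and obtained a partial result for surfaces with a positive bound. To our knowledge, the problem has remained open in dimensions three and higher even for the round sphere. The answer there cannot be given by half-balls alone. The complement of a convex body is in general larger than a hemisphere, and there is a whole range of volumes for which the extremal sets have a different shape.

In this article we solve the problem on the sphere. We show that the complement of a lune has the smallest isoperimetric profile among all complements of convex bodies of the same volume, simultaneously for all enclosed volumes, and we compute this profile. The extremal sets are half-balls for small volumes, dihedral sectors for intermediate volumes, and complements of half-balls for large volumes. Equality at a single intermediate volume forces the obstacle to be a lune.

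\section{Statement of principal results}

Let $\Sn\subset\R^{n+1}$ be the unit sphere, where $n\ge2$, and put $m=n-1$. We write $|E|$ for the volume of $E\subseteq\Sn$, $P(E;U)$ for its perimeter in an open set $U$, and $\omega_k$ for the $k$-dimensional measure of $\mathbb{S}^k$. All sets are assumed measurable. The open geodesic ball $B(o,r)$ has volume and perimeter
\[V(r)=\omega_m\int_0^r\sin^m t\,dt\qquad\text{and}\qquad A(r)=\omega_m\sin^m r.\]
By a \emph{convex body} we mean a closed set $C\subsetneq\Sn$ with nonempty interior such that the cone $\{\lambda x:\lambda\ge0,\ x\in C\}$ is convex. Antipodal points are allowed. Since $C$ lies in a closed hemisphere, its complement $\Omega=\Sn\setminus C$ satisfies $|\Omega|\ge\omega_n/2$.

Define a function $j\colon[0,\infty)\to[0,\infty)$ by
\[j\Big(\frac{V(r)}2\Big)=\frac{A(r)}2\quad\text{for }0\le r\le\frac\pi2,\qquad\quad j(v)=\frac{\omega_m}2\quad\text{for }v\ge\frac{\omega_n}4.\]
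Our main result is the following.

\begin{main}\label{thm1}
If $C\subset\Sn$ is a convex body and $\Omega=\Sn\setminus C$, then every $E\subseteq\Omega$ satisfies
\begin{equation}\label{iso}
P(E;\Omega)\ge j\big(\min\{|E|,|\Omega\setminus E|\}\big).
\end{equation}
\end{main}

The next example shows that (\ref{iso}) is sharp for all possible values of $|C|$ and $|E|$.

\medskip
\noindent{\bf Example.} For $0<\beta<2\pi$, consider the sector
\[W_\beta=\{(s\cos\varphi,s\sin\varphi,z)\in\Sn: s>0,\ 0<\varphi<\beta,\ z\in\R^{n-1}\},\]
which has volume $\beta\omega_n/2\pi$. If $\beta\ge\pi$, then $\Sn\setminus W_\beta$ is a convex body. The bodies congruent to one of these are called \emph{lunes}. Each of the two faces of a lune is an $m$-dimensional hemisphere. A half-ball of any radius $r\le\pi/2$ can therefore be placed on a face, and this gives equality in (\ref{iso}) for $|E|\le\omega_n/4$. The complements of these half-balls in $W_\beta$ give equality for $|W_\beta\setminus E|\le\omega_n/4$. The remaining volumes are those of the sectors $W_\alpha$ with $\pi/2\le\alpha\le\beta-\pi/2$, and $P(W_\alpha;W_\beta)=\omega_m/2$.

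\medskip
Our second result says that no other shapes are extremal.

\begin{main}\label{thm2}
Let $C$ be a convex body and let $E\subset\Omega$ with $0<|E|<|\Omega|$. Equality holds in $(\ref{iso})$ if and only if, up to null sets, one of the following holds.
\begin{enumerate}
\item[(i)] There are orthogonal unit vectors $o,u$ and $0<r<\pi/2$ such that
\[B(o,r)\cap u^\perp\subset C\subseteq\{x:x\cdot u\le0\},\]
and $E$ or $\Omega\setminus E$ is the half-ball $\{x\in B(o,r):x\cdot u>0\}$.
\item[(ii)] After an isometry, $\Omega=W_\beta$ and $E=W_\alpha$, where $\pi/2\le\alpha\le\beta-\pi/2$.
\end{enumerate}
\end{main}

Finally, we give two applications. Let $\lambda(r)$ be the first Dirichlet eigenvalue of $B(o,r)$. Write the first nonzero Neumann eigenvalue of $\Omega$ as $\sigma(\sigma+n-1)$ with $\sigma=\sigma(C)>0$. Thus $\sigma(C)$ is the least positive degree of a homogeneous harmonic function with Neumann boundary condition outside the cone over $C$. It governs the regularity of solutions at the vertex.

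\begin{main}\label{thm3}
Let $C\subset\Sn$ be a convex body.
\begin{enumerate}
\item[(a)] If $u\in H^1(\Omega)$ and $|\{u\ne0\}|\le V(r)/2$, where $0<r\le\pi/2$, then
\[\int_\Omega|\nabla u|^2\ge\lambda(r)\int_\Omega u^2.\]
\item[(b)] In every dimension, $\sigma(C)>3/10$.
\end{enumerate}
\end{main}

Half-balls on a lune show that (a) is sharp. We do not claim this for (b), but lunes show that $3/10$ cannot be replaced by a number larger than $1/2$.

As in Gromov's proof of L\'evy's inequality \cite{Gromov} and in \cite{CGR07}, we estimate the mean curvature of a minimizer. The obstacle is handled by passing to the cone over $C$ and applying, in $\R^{n+1}$, an estimate for normal cones from \cite{CGR06}. We collect background material in Section 3 and prove the version of this estimate that we need in Section 4. In Section 5 we study minimizers of the difference of the two sides of (\ref{iso}). Theorems \ref{thm1} and \ref{thm2} are proved in Section 6, and Theorem \ref{thm3} in Section 7.

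\section{Background material on convexity and perimeter}

In this section we recall what we need about spherical convex bodies and almost minimizing sets. General references are \cite{Schneider} for convexity and \cite{Maggi} for sets of finite perimeter.

Let $K$ be a closed convex cone in a Euclidean space of dimension at least two. If $K$ is not a hyperplane, then the set of unit vectors outside $K$ is connected. This is clear if $K$ is a subspace. Otherwise there is $v\in K$ with $-v\notin K$, and the complement of $K$ is star-shaped with respect to $-v$. In particular, the complement of a convex body in $\Sn$ is connected.

For a convex body $C$ and $p\in\inte C$, let
\[X_p(x)=p-(x\cdot p)x,\qquad x\in\Sn.\]
The flow of $X_p$ moves every point other than $\pm p$ towards $p$ along a geodesic. Note that $-p\notin C$. Hence, for positive times, this flow maps $C$ into $\inte C$, and the flow of $\phi X_p$ maps $C$ into $C$ for every smooth function $\phi\ge0$.

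\begin{lem}\label{approx}
Let $C$ be a convex body and let $E\subseteq\Omega$ have finite perimeter in $\Omega$. There are convex bodies $C_i\subset C$ with smooth boundary and sets $E_i\subseteq\Omega_i=\Sn\setminus C_i$ such that
\[|\Omega_i\setminus\Omega|\to0,\qquad|E_i\triangle E|\to0,\qquad\limsup_{i\to\infty}P(E_i;\Omega_i)\le P(E;\Omega).\]
\end{lem}

\begin{proof}
Fix $p\in\inte C$ and let $\Phi_i$ be the flow of $X_p$ at time $1/i$. The set $\inte C$ lies in an open hemisphere. The gnomonic projection of this hemisphere is a diffeomorphism onto $\R^n$ under which spherical and Euclidean convexity correspond (see, e.g., \cite[Lemma 4.2]{BS}). A compact subset of an open convex set in $\R^n$ lies in a smooth convex body contained in that set. So there is a smooth convex body $C_i$ with $\Phi_i(C)\subseteq C_i\subset C$, that is, $\Omega\subset\Omega_i\subseteq\Phi_i(\Omega)$. Put $E_i=\Phi_i(E)\cap\Omega_i$. Then
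\[P(E_i;\Omega_i)\le P(\Phi_i(E);\Phi_i(\Omega))\qquad\text{and}\qquad|E_i\triangle E|\le|\Phi_i(E)\triangle E|.\]
The assertions follow, since $\Phi_i$ converges smoothly to the identity.
\end{proof}

Next, consider an $n$-dimensional manifold with a Lipschitz Riemannian metric. A set $F$ of locally finite perimeter is \emph{almost minimizing} if every point has a neighborhood $U$ such that, for some $\Lambda\ge0$,
\[P(F;U)\le P(G;U)+\Lambda|F\triangle G|\qquad\text{whenever }F\triangle G\Subset U.\]
We denote the support of its perimeter measure by $\partial F$. The following facts belong to the standard regularity theory; see \cite{Tamanini} and \cite[Chapters 21, 26, 28]{Maggi}, and \cite{Morgan} for the Riemannian setting, including Lipschitz metrics.

\begin{prop}\label{reg}
Let $F$ be almost minimizing and let $x\in\partial F$. Choose coordinates centered at $x$ in which the metric is Euclidean at the origin.
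\begin{enumerate}
\item[(a)] For some sequence $\lambda_i\to\infty$, the sets $\lambda_iF$ converge in $L^1_{\rm loc}$ to a perimeter minimizing cone $K$ with $0\in\partial K$. Every point of $\partial K$ is a limit of points of $\lambda_i\partial F$.
\item[(b)] If $\partial K$ lies in a closed half-space, then $K$ is a half-space.
\item[(c)] Suppose that the metric is smooth. Then the perimeter measure of $F$ is the restriction of $\Hm$ to $\partial F$. If $K$ is a half-space, then $F$ is a domain with $C^{1,\gamma}$ boundary near $x$, for some $\gamma>0$.
\end{enumerate}
\end{prop}

Points of $\partial F$ with the last property are called \emph{regular}.

\section{Restricted normal cones}

Let $\Gamma\subset\R^{n+1}$ be nonempty and compact. The support function of $\Gamma$ is differentiable almost everywhere. Therefore, for almost every $y$, the function $x\mapsto x\cdot y$ attains its maximum on $\Gamma$ at a unique point, which we denote by $\tau(y)$.

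The next lemma is a form of the estimate of Choe, Ghomi, and Ritor\'e \cite{CGR06} for restricted normal cones. We need it with a strict inequality in the definition of the set, so we include a proof. The half-line property on which the proof rests is also used in \cite{FJMP}.

\begin{lem}\label{half}
Let $N\colon\Gamma\to\Sn$ be continuous and suppose that $(x'-x)\cdot N(x)\le0$ for all $x,x'\in\Gamma$. Then
\[\big|\{y\in\Sn:y\cdot N(\tau(y))>0\}\big|\ge\frac{\omega_n}2.\]
\end{lem}

\begin{proof}
Let $\gamma_k$ be the standard Gaussian measure on $\R^k$, and let $g(s)=\gamma_1([s,\infty))$. We show that, for $s>0$,
\begin{equation}\label{gauss}
\gamma_{n+1}\{y:y\cdot N(\tau(y))\ge s\}\ge g(s).
\end{equation}
First let $\Gamma$ be finite. The normal cones
\[K_x=\{y:(x'-x)\cdot y\le0\text{ for all }x'\in\Gamma\},\qquad x\in\Gamma,\]
partition $\R^{n+1}$ up to a null set. By assumption, $K_x+tN(x)\subseteq K_x$ for $t\ge0$. So if a line parallel to $N(x)$ is parametrized by $y\cdot N(x)$, its intersection with $K_x$ is empty, or the whole line, or a half-line $[a,\infty)$. Since $g(\max\{a,s\})\ge g(a)g(s)$, Fubini's theorem yields
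\[\gamma_{n+1}\{y\in K_x:y\cdot N(x)\ge s\}\ge g(s)\,\gamma_{n+1}(K_x).\]
Summation over $x$ gives (\ref{gauss}).

In general, choose an increasing sequence of finite subsets of $\Gamma$ with dense union, and let $\tau_i$ be the corresponding maps. Then $\tau_i\to\tau$ almost everywhere. Hence almost every $y$ which satisfies $y\cdot N(\tau_i(y))\ge s$ for infinitely many $i$ also satisfies $y\cdot N(\tau(y))\ge s$, and (\ref{gauss}) follows from the finite case.

Letting $s\to0$, we see that the cone $\{y:y\cdot N(\tau(y))>0\}$ has Gaussian measure at least $1/2$. This is the assertion.
\end{proof}

If $C\subset\Sn$ is a smooth convex body with outer unit normal $N$, then $N(x)^\perp$ supports the cone over $C$ at $x\in\partial C$. Thus $x'\cdot N(x)\le0=x\cdot N(x)$ for all $x'\in C$, and Lemma \ref{half} applies to every nonempty compact subset of $\partial C$.

\section{Auxiliary results}

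In this section we prove the estimate from which both Theorem \ref{thm1} and Theorem \ref{thm2} will be derived. For a convex body $C$ and $0\le v\le|\Omega|$, put
\[J_C(v)=j(\min\{v,|\Omega|-v\})=j(v)+j(|\Omega|-v)-\frac{\omega_m}2.\]
The two expressions agree because one of $v$ and $|\Omega|-v$ is at least $\omega_n/4$. Since $j'(V(r)/2)=m\cot r$, the function $j$ is continuously differentiable on $(0,\infty)$. Consequently $J_C$ is continuously differentiable on $(0,|\Omega|)$, and on this whole interval
\begin{equation}\label{ode}
J_C\cdot\Big(1+\frac{(J_C')^2}{m^2}\Big)^{m/2}=\frac{\omega_m}2.
\end{equation}

For $w\in C^\infty(\Sn)$ we consider the functional
\begin{equation}\label{func}
F\mapsto P(F;\Omega)-J_C(|F|)+\int_Fw
\end{equation}
on all subsets of $\Omega$, with no volume constraint. It has a minimizer, by compactness and lower semicontinuity of the perimeter. The function $w$ will be needed only for the equality cases.

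Throughout this section, $F$ is a minimizer of (\ref{func}) with $0<|F|<|\Omega|$. We denote by $\Sigma\subset\Omega$ the support of its perimeter measure in $\Omega$, and by $\overline\Sigma$ the closure of $\Sigma$ in $\Sn$. Since $\Omega$ is connected, $\Sigma$ is not empty. As $J_C$ is Lipschitz near $|F|$, there are $\Lambda,\eta>0$ with
\begin{equation}\label{almost}
P(F;\Omega)\le P(G;\Omega)+\Lambda|F\triangle G|\qquad\text{for }G\subseteq\Omega,\ |F\triangle G|\le\eta.
\end{equation}
In particular, $F$ is almost minimizing in $\Omega$.

Let $\Sigma_0$ be the set of regular points of $\Sigma$, and let $\nu$ be the outer unit normal of $F$ on $\Sigma_0$. By the Euler--Lagrange equation and elliptic regularity, $\Sigma_0$ is smooth, and the arithmetic mean $h$ of its principal curvatures $\kappa_1,\dots,\kappa_m$ is given by
\begin{equation}\label{EL}
mh=J_C'(|F|)-w.
\end{equation}
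Our sign convention is that $h=\cot r$ for a ball of radius $r$. So far, no smoothness of $C$ has been used.

The first lemma is a weak form of the statement that $\Sigma$ meets $\partial C$ orthogonally. It is proved by the usual reflection argument (cf.\ \cite{Gruter}).

\begin{lem}\label{bdry}
Let $C$ be smooth, with outer unit normal $N$, and let $y\in\Sn$. If the maximum of $z\mapsto z\cdot y$ on $\overline\Sigma$ is attained at $x\in\partial C$, then $y\cdot N(x)\le0$.
\end{lem}

\begin{proof}
Suppose that $a=y\cdot N(x)>0$. Take Fermi coordinates $(z',z_n)$ for $\partial C$, centered at $x$, such that $\Omega$ corresponds to $\{z_n>0\}$ and the metric is Euclidean at the origin. Extend the metric and the set $F$ from $\{z_n>0\}$ by reflection in $\{z_n=0\}$. We obtain a Lipschitz metric and a symmetric set $\widetilde F$. The perimeter measure of $\widetilde F$ does not charge $\{z_n=0\}$, since its two traces agree there.

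Let $U$ be a small symmetric neighborhood of the origin, with open halves $U^\pm$, and let $\widetilde F\triangle G\Subset U$. Applying (\ref{almost}) to each half of $G$, we get
\[P(\widetilde F;U)=2P(F;U^+)\le P(G;U^+)+P(G;U^-)+\Lambda|\widetilde F\triangle G|.\]
Hence $\widetilde F$ is almost minimizing. Moreover, $\partial\widetilde F$ is the union of $\overline\Sigma$ and its mirror image, so it contains the origin. Let $K$ be a cone as in Proposition \ref{reg}(a). It is symmetric with respect to $\{z_n=0\}$.

In our coordinates, the differential at $x$ of the height function in direction $y$ has the form $b\cdot z'+az_n$. Since this function is maximal on $\overline\Sigma$ at $x$,
\[\partial K\subseteq\{b\cdot z'+a|z_n|\le0\}.\]
By Proposition \ref{reg}(b), $K$ is a half-space. Adding the last inequality for two opposite points of the hyperplane $\partial K$ shows that $\partial K=\{z_n=0\}$. This contradicts the symmetry of $K$.
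\end{proof}

For $x\in\Sigma_0$, define $\rho(x)\in(0,\pi)$ by $\cot\rho(x)=h(x)$. We parametrize the great circle normal to $\Sigma_0$ at $x$ by
\[y(x,\theta)=\cos(\theta-\rho(x))\,x+\sin(\theta-\rho(x))\,\nu(x).\]
Note that
\begin{equation}\label{ends}
y(x,\pi)=-y(x,0)\qquad\text{and}\qquad x\cdot y(x,0)=\cos\rho(x).
\end{equation}
Let
\[T(x)=\{\theta\in[0,\pi]:(z-x)\cdot y(x,\theta)\le0\text{ for all }z\in\overline\Sigma\},\qquad q(x)=\frac{\omega_m}{\omega_n}\int_{T(x)}\sin^m\theta\,d\theta.\]
Then $0\le q\le1$, because $\int_0^\pi\sin^m\theta\,d\theta=\omega_n/\omega_m$.

We now combine Lemmas \ref{half} and \ref{bdry} with the Jacobian estimate of Heintze and Karcher \cite{HK}.

\begin{prop}\label{key}
If $C$ is smooth, then
\[\int_{\Sigma_0}q\,(1+h^2)^{m/2}\,d\Hm\ge\frac{\omega_m}2.\]
\end{prop}

\begin{proof}
Let $Y$ be the set of all $y\in\Sn\setminus(\Sigma\cup-\Sigma)$ for which the maximum of $z\mapsto z\cdot y$ on $\overline\Sigma$ is attained at some point of $\Sigma$. We claim that
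\begin{equation}\label{Y}
|Y|\ge\frac{\omega_n}2.
\end{equation}
The set $\Sigma\cup-\Sigma$ is null by Proposition \ref{reg}(c). So the claim is clear if $\Gamma=\overline\Sigma\cap\partial C$ is empty. Otherwise, let $\tau$ be the map associated with $\Gamma$ in Section 4, and suppose that $y\cdot N(\tau(y))>0$. If the maximum on $\overline\Sigma$ were attained in $\Gamma$, it would be attained at $\tau(y)$, contrary to Lemma \ref{bdry}. Thus (\ref{Y}) follows from Lemma \ref{half}.

Let $y\in Y$, and let $x\in\Sigma$ be a point where the maximum is attained. Since $y\ne\pm x$, the height function has nonzero differential at $x$. The boundary of a blow-up of $F$ at $x$ therefore lies in a half-space, and $x\in\Sigma_0$ by Proposition \ref{reg}. The first order condition for a maximum gives
\[y=\Psi(x,t):=\cos t\,x+\sin t\,\nu(x)\]
for some $t\in\R/2\pi\mathbb{Z}$. The second order condition gives $\cos t+\kappa_i\sin t\ge0$ for all $i$. Writing $t=\theta-\rho(x)$, we see that the mean of these $m$ numbers is
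\[\cos t+h\sin t=\frac{\sin\theta}{\sin\rho}=(1+h^2)^{1/2}\sin\theta.\]
Hence we may take $\theta\in[0,\pi]$, and then $\theta\in T(x)$. By the inequality between the arithmetic and the geometric mean, the Jacobian of $\Psi$ at $(x,t)$ satisfies
\[\prod_{i=1}^m(\cos t+\kappa_i\sin t)\le(1+h^2)^{m/2}\sin^m\theta.\]
The area formula now yields
\[|Y|\le\int_{\Sigma_0}(1+h^2)^{m/2}\int_{T(x)}\sin^m\theta\,d\theta\,d\Hm(x)=\frac{\omega_n}{\omega_m}\int_{\Sigma_0}q\,(1+h^2)^{m/2}\,d\Hm.\]
Together with (\ref{Y}), this completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

We begin with Theorem \ref{thm1}, which in the notation of Section 5 reads as follows.

\begin{theorem}\label{ineq}
For every convex body $C$ and every $E\subseteq\Omega$, we have $P(E;\Omega)\ge J_C(|E|)$.
\end{theorem}

\begin{proof}
By Lemma \ref{approx} and the continuity of $j$, we may assume that $C$ is smooth. Let $F$ minimize (\ref{func}) with $w=0$. It suffices to prove the inequality for $F$. It is trivial if $|F|$ equals $0$ or $|\Omega|$. Otherwise $h=J_C'(|F|)/m$ by (\ref{EL}), and Proposition \ref{key} gives
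\[P(F;\Omega)\Big(1+\frac{J_C'(|F|)^2}{m^2}\Big)^{m/2}\ge\frac{\omega_m}2.\]
By (\ref{ode}), this means that $P(F;\Omega)\ge J_C(|F|)$.
\end{proof}

We remark that the Euclidean inequality of \cite{CGR07} is a limiting case. For a convex body $K\subset\R^n$ and a bounded set $E\subset\R^n\setminus K$, apply Theorem \ref{ineq} to the inverse gnomonic images of $\varepsilon K$ and $\varepsilon E$, and let $\varepsilon\to0$.

\medskip
We turn to the equality cases. Let $C$ be any convex body, and suppose that
\[P(E;\Omega)=J_C(|E|),\qquad0<|E|\le|\Omega|/2.\]
The upper bound on $|E|$ is no restriction, since $E$ may be replaced by $\Omega\setminus E$. There is a unique $r\in(0,\pi/2]$ with
\[J_C(|E|)=\frac{A(r)}2\qquad\text{and}\qquad J_C'(|E|)=m\cot r,\]
and $r=\pi/2$ if and only if $|E|\ge\omega_n/4$. By Theorem \ref{ineq}, $E$ minimizes (\ref{func}) with $w=0$. From now on, $\Sigma$ denotes the support of the perimeter measure of $E$ in $\Omega$.

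Proposition \ref{key} does not apply to $E$ unless $C$ is smooth. We therefore approximate $E$ by minimizers of penalized problems outside smooth bodies, a device used in \cite{CL,FM}. It will be enough to find one point on each of these minimizers at which $q$ is close to $1$.

\begin{lem}\label{sphere}
There is $o\in\Sn$ such that $\Sigma\subseteq\partial B(o,r)$.
\end{lem}

\begin{proof}
The set $\Sigma$ is null and relatively closed in $\Omega$. Its complement in $\Omega$ is the disjoint union of two open sets, which agree almost everywhere with $E$ and $\Omega\setminus E$. Choose $w_0\in C^\infty(\Sn)$ with $|w_0|\le1$ which is negative on the first of them, positive on the second, and zero elsewhere. Then, for every $G\subseteq\Sn$,
\begin{equation}\label{pen}
\int_Gw_0-\int_Ew_0=\int_{G\triangle E}|w_0|.
\end{equation}

Take $C_i$ and $E_i$ from Lemma \ref{approx}, and put $D_i(G)=P(G;\Omega_i)-J_{C_i}(|G|)$ for $G\subseteq\Omega_i$. Then $D_i\ge0$ by Theorem \ref{ineq}, and $\varepsilon_i=D_i(E_i)\to0$. Let $\delta_i=\sqrt{\varepsilon_i}+1/i$, and let $F_i$ minimize (\ref{func}) for the body $C_i$ and the function $w=\delta_iw_0$. Comparing $F_i$ with $E_i$ and using (\ref{pen}), we obtain
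\[D_i(F_i)+\delta_i\int_{F_i\triangle E}|w_0|\le\varepsilon_i+\delta_i|E_i\triangle E|=o(\delta_i).\]
Since $|w_0|>0$ almost everywhere in $\Omega$ and $|\Omega_i\setminus\Omega|\to0$, it follows that
\[|F_i\triangle E|\to0\qquad\text{and}\qquad P(F_i;\Omega_i)\to\frac{A(r)}2.\]

For large $i$ we have $0<|F_i|<|\Omega_i|$, so Section 5 applies to $F_i$. We mark the objects defined there with the index $i$. By (\ref{EL}), $h_i\to\cot r$ uniformly. Therefore
\[P(F_i;\Omega_i)\sup(1+h_i^2)^{m/2}\to\frac{A(r)}{2\sin^mr}=\frac{\omega_m}2.\]
By Proposition \ref{key}, there are regular points $x_i\in\Sigma_i$ with $q_i(x_i)\to1$. Consequently, there are $\theta_i,\theta_i'\in T_i(x_i)$ with $\theta_i\to0$ and $\theta_i'\to\pi$. After passing to a subsequence, $x_i\to x$ and $y_i(x_i,0)\to o$. Then, by (\ref{ends}),
\[y_i(x_i,\theta_i)\to o,\qquad y_i(x_i,\theta_i')\to-o,\qquad x\cdot o=\cos r.\]

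Let $z\in\Sigma$. By lower semicontinuity of the perimeter in small balls around $z$, there are $z_i\in\Sigma_i$ with $z_i\to z$. Passing to the limit in
\[(z_i-x_i)\cdot y_i(x_i,\theta_i)\le0\qquad\text{and}\qquad(z_i-x_i)\cdot y_i(x_i,\theta_i')\le0,\]
we conclude that $z\cdot o=x\cdot o=\cos r$.
\end{proof}

It remains to determine which part of the sphere $\partial B(o,r)$ is occupied by $\Sigma$.

\begin{proof}[Proof of Theorem \ref{thm2}]
The sets in (i) and (ii) clearly give equality. Conversely, let $E$, $r$, and $\Sigma$ be as above, and let $S=\partial B(o,r)$ be the sphere from Lemma \ref{sphere}.

Near a point of $S\cap\Omega$, the indicator function of $E$ is almost everywhere constant on each side of $S$. Hence $\Sigma$ is open and closed in $S\cap\Omega=S\setminus C$, and all its points are regular. If $\partial\Sigma$ denotes its boundary relative to $S$, we have
\begin{equation}\label{halfarea}
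\partial\Sigma\subseteq S\cap C\qquad\text{and}\qquad\Hm(\Sigma)=\tfrac12\Hm(S).
\end{equation}

\emph{Case 1: $r=\pi/2$.} Now $S$ is a great sphere, and $S\cap C$ is its intersection with a closed convex cone in $o^\perp$. If $S\cap C$ is a great $(m-1)$-sphere, then $\Sigma$ is one of the two open hemispheres of $S$ which it bounds. Otherwise $S\setminus C$ is connected, so that $\Sigma=S\setminus C$. In this situation the closed set $S\cap C$ lies in a closed hemisphere of $S$, and it equals this hemisphere by (\ref{halfarea}).

Either way, $\Sigma$ is an open hemisphere of $S$ whose boundary lies in $C$. The cone over $C$ thus contains the $(n-1)$-dimensional subspace spanned by $\partial\Sigma$, and it is the sum of this subspace and a planar convex cone. So $\Omega$ is a sector with edge $\partial\Sigma$, and $\Sigma$ divides it into the two sectors $E$ and $\Omega\setminus E$. Both have volume at least $\omega_n/4$, hence angle at least $\pi/2$. This is (ii).

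\emph{Case 2: $r<\pi/2$.} By (\ref{EL}), $h=\cot r>0$ on $\Sigma$. Therefore the outer normal $\nu$ of $E$ along $\Sigma$ is the outer normal of $B(o,r)$.

We vary $E$ by pushing it into the obstacle. Let $p\in\inte C$, let $\phi\ge0$ be smooth, and let $\Phi_t$ be the flow of $X=\phi X_p$. For $t\ge0$ we have $\Omega\subseteq\Phi_t(\Omega)$. Hence $E_t=\Phi_t(E)\cap\Omega$ satisfies
\begin{equation}\label{var}
\Hm(\Phi_t(\Sigma))\ge P(E_t;\Omega)\ge J_C(|E_t|),
\end{equation}
with equality for $t=0$. Let $\nu_t$ be the normal of $\Phi_t(\Sigma)$ corresponding to $\nu$. If $\chi\in C_c^\infty(\Omega)$, then $\chi\circ\Phi_t$ has compact support in $\Omega$ for $t\ge0$, and so
\[\frac d{dt}\int_{\Phi_t(E)}\chi=\int_{\Phi_t(\Sigma)}\chi\,X\cdot\nu_t\,d\Hm.\]
Integrating in $t$ and letting $\chi$ increase to $1$ on $\Omega$, we get
\[|E_t|-|E|=\int_0^t\int_{\Phi_s(\Sigma)\cap\Omega}X\cdot\nu_s\,d\Hm\,ds=t\int_\Sigma X\cdot\nu\,d\Hm+o(t).\]
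The last step follows by dominated convergence, since $\Omega$ is open. Let $Z_p$ be the component of $X_p$ tangent to $S$. Differentiating (\ref{var}) from the right at $t=0$, we arrive at
\begin{equation}\label{div}
\int_\Sigma\dv_S(\phi Z_p)\,d\Hm=\int_\Sigma(\dv_SX-m\cot r\,X\cdot\nu)\,d\Hm\ge0.
\end{equation}

Let $\Theta_t$ be the flow of $Z_p$ on $S$, with Jacobian $\operatorname{Jac}\Theta_t$. For smooth $\psi\ge0$ on $S$, inequality (\ref{div}) gives
\[\frac d{dt}\int_{\Theta_t(\Sigma)}\psi\,d\Hm=\int_\Sigma\dv_S\big((\psi\circ\Theta_t)(\operatorname{Jac}\Theta_t)Z_p\big)\,d\Hm\ge0.\]
Thus $\Theta_t(\Sigma)$ contains almost all of $\Sigma$, that is,
\begin{equation}\label{mono}
\Hm\big(\Theta_t(S\setminus\Sigma)\cap\Sigma\big)=0\qquad\text{for }t\ge0.
\end{equation}

Identify $S$ with the unit sphere of $o^\perp$ by means of $\xi\mapsto\cos r\,o+\sin r\,\xi$. Let $p'$ denote the orthogonal projection of $p$ onto $o^\perp$, and let $Q\subseteq S$ be the closure of
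\[\{p'/|p'|:p\in\inte C,\ p'\ne0\}.\]
The cone over $Q$ is convex and has interior points in $o^\perp$. Moreover, $S\cap C\subseteq Q$, since every point of $C$ is a limit of interior points.

If $p'\ne0$, then $Z_p$ is a positive multiple of the gradient of $\xi\mapsto\xi\cdot p'$. So $\Theta_t(\xi)\to p'/|p'|$ as $t\to\infty$, for all $\xi$ but one. Since $\Sigma$ is open in $S$ and $S\setminus\Sigma$ has positive measure, (\ref{mono}) implies that $p'/|p'|\notin\Sigma$. It follows that $\Sigma\subseteq S\setminus Q$. The latter set is connected and does not meet $\partial\Sigma$, by (\ref{halfarea}). Hence $\Sigma=S\setminus Q$. Using (\ref{halfarea}) once more, we see that the convex set $Q$ is a closed hemisphere $\{\xi:\xi\cdot u\le0\}$, where $u\in o^\perp$ is a unit vector.

By the definition of $Q$, we have $C\subseteq\{x:x\cdot u\le0\}$. Furthermore, $C$ contains $\partial\Sigma=S\cap u^\perp$ and therefore, by convexity, $B(o,r)\cap u^\perp$. The half-ball $\{x\in B(o,r):x\cdot u>0\}$ thus lies in $\Omega$, and there it has the same boundary and the same outer normal as $E$. Since $\Omega$ is connected, the two sets agree almost everywhere. This is (i).
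\end{proof}

\section{Eigenvalue estimates}

In this final section we deduce Theorem \ref{thm3} from Theorem \ref{thm1} by rearrangement.

Let $u\in H^1(\Omega)$ be nonnegative with $|\{u>0\}|\le|\Omega|/2$. Let $f$ be its decreasing rearrangement, extended by zero to $(0,\infty)$. By Theorem \ref{thm1}, we have $P(\{u>s\};\Omega)\ge j(|\{u>s\}|)$ for all $s>0$. The classical argument with the coarea formula and the Cauchy--Schwarz inequality (see, e.g., \cite{BM}) then shows that $f$ is locally absolutely continuous and that
\begin{equation}\label{PS}
\int_0^\infty f^2\,dv=\int_\Omega u^2,\qquad\int_0^\infty j^2(f')^2\,dv\le\int_\Omega|\nabla u|^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $0<r\le\pi/2$, and let $g$ be locally absolutely continuous on $(0,V(r)/2]$ with $g(V(r)/2)=0$. The Dirichlet eigenvalue inequality on $B(o,r)$, applied to the radial function whose value at distance $t$ from $o$ is $g(V(t)/2)$, reads
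\begin{equation}\label{rad}
\lambda(r)\int_0^{V(r)/2}g^2\,dv\le\int_0^{V(r)/2}j^2(g')^2\,dv.
\end{equation}
Combining this with (\ref{PS}) for $|u|$ proves (a).

For (b), let $\mu$ be the first nonzero Neumann eigenvalue of the Lipschitz domain $\Omega$. The positive or the negative part $u$ of a corresponding eigenfunction satisfies $|\{u>0\}|\le|\Omega|/2$ and $\int|\nabla u|^2=\mu\int u^2>0$. Let $f$ be its rearrangement and put $a=\omega_n/4$, so that $f$ vanishes on $[2a,\infty)$. Denote by $I_1$ and $I_2$ the integrals of $j^2(f')^2$ over $(0,a)$ and $(a,2a)$.

Write $f=f_1+f_2$, where $f_2=\min\{f,f(a)\}$. Since $\lambda(\pi/2)=n$, inequality (\ref{rad}) gives $\|f_1\|_2^2\le I_1/n$. On $(a,2a)$ we have $j=\omega_m/2$, and $f(2a)=0$. The Cauchy--Schwarz and Wirtinger inequalities therefore give
\[\|f_2\|_2^2=af(a)^2+\int_a^{2a}f^2\,dv\le\Big(1+\frac4{\pi^2}\Big)b_m^2I_2,\qquad b_m=\frac{\omega_n}{2\omega_m}=\int_0^{\pi/2}\sin^mt\,dt.\]
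From $\|f\|_2\le\|f_1\|_2+\|f_2\|_2$, the Cauchy--Schwarz inequality, and (\ref{PS}), we obtain
\[\frac1\mu\le\frac1n+\Big(1+\frac4{\pi^2}\Big)b_m^2.\]

We have to show that $0.3\,(m+0.3)<\mu$. For $m=1$ we have $b_1=1$, so $\mu>1/2$, which is enough. For $m\ge2$ we use $b_m^2\le b_mb_{m-1}=\pi/(2m)$ and $\pi/2+2/\pi<2.21$. This yields
\[\frac{m+0.3}\mu\le3.21+\frac{0.663}m-\frac{0.7}{m+1}\le3.21+\frac{0.7}{m(m+1)}<\frac{10}3.\qedhere\]
\end{proof}

On the sector $W_\beta$, the function $s^{\pi/\beta}\cos(\pi\varphi/\beta)$ is the restriction of a harmonic function of degree $\pi/\beta$ which satisfies the Neumann condition. Letting $\beta\to2\pi$, we see that the infimum of $\sigma(C)$ over all convex bodies lies between $3/10$ and $1/2$ in every dimension. We do not know whether it equals $1/2$.

\end{document}
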